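\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Optimal bound and quantization]{The optimal universal bound and energy quantization for the Lane-Emden problem in nonsmooth planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $p>1$, the largest value that a positive solution of $-\Delta u=u^p$ in a disc can take at the centre is attained by the Dirichlet solution, and only by it. This gives the best constant in the universal bound for the planar Lane-Emden equation. We deduce a formula for the limit heights and energies, as $p\to+\infty$, in bounded domains without small holes, with no regularity of the boundary. Convergence of the $L^\infty$-norm to $\sqrt e$ and quantization of the energy to multiples of $8\pi e$ hold in all Lipschitz domains, with no energy assumption if the domain is simply connected. Both fail in a bi-Lipschitz image of the disc.
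\end{abstract}

\maketitle

\section{Introduction}

We study the height and the energy of solutions to the Lane-Emden problem
\begin{equation}\label{problem}
\left\{\begin{array}{ll}-\Delta u=u^p&\mbox{ in }\Omega\\ u>0&\mbox{ in }\Omega\\ u=0&\mbox{ on }\partial\Omega\end{array}\right.\tag{$\mathcal P_p$}
\end{equation}
where $p>1$ and $\Omega\subset\R^2$ is a bounded domain, not necessarily smooth. Solutions are taken in $H^1_0(\Omega)$; they are bounded, and smooth in $\Omega$. We write $d(x)=\operatorname{dist}(x,\partial\Omega)$, and we denote by $G$ the Dirichlet Green function and by $H(x,y)=G(x,y)+\frac1{2\pi}\log|x-y|$ its regular part.

\medskip

Suppose for the moment that $\Omega$ is smooth. Least energy solutions satisfy $p\|\nabla u_p\|_2^2\to8\pi e$ by Ren and Wei \cite{RW1,RW2}, and $\|u_p\|_\infty\to\sqrt e$ by Adimurthi and Grossi \cite{AG}. De Marchis, Ianni and Pacella \cite{DIP} considered arbitrary families with
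\begin{equation}\label{energy}
p\|\nabla u_p\|_2^2\le C.
\end{equation}
They showed that, along a subsequence, such a family concentrates at $k$ interior points, with limit heights $m_i\ge\sqrt e$ and limit energy $8\pi\sum m_i^2$. Their conjecture $m_i=\sqrt e$ was proved by De Marchis, Grossi, Ianni and Pacella \cite{DGIP} and, independently, by Thizy \cite{Th}. Hence
\begin{equation}\label{known}
\|u_p\|_\infty\to\sqrt e,\qquad p\|\nabla u_p\|_2^2\to8\pi e\cdot k .
\end{equation}

\medskip

Kamburov and Sirakov \cite{KS} obtained $\|u_p\|_\infty\le C(\Omega)$ in $C^2$ domains without assuming \eqref{energy}. The bound \eqref{energy} holds automatically in smooth strictly star-shaped domains \cite{KS}, and more generally in smooth simply connected ones (Battaglia \cite{Bat}). In multiply connected domains every $k$ occurs \cite{EMP}, so it is a real restriction there. Recently Wang, Wei, Wu and Zhao \cite{WWWZ} developed an interior blow-up analysis which needs neither boundary nor sign conditions, under a bound on $p\int|u_p|^{p-1}$.

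\medskip

The conjecture of \cite{DIP} amounts to the upper bound $m_i\le\sqrt e$. We show that this is the limit of an exact inequality, which holds for each $p$ and requires no boundary condition, no energy bound and no regularity of $\Omega$. Let $V$ be the radial solution of $-\Delta V=V^p$ with $V(0)=1$, let $R_p$ be its first zero, and set
\[
\Lambda_p=R_p^{2/(p-1)}.
\]
By \cite{GNN}, $\Lambda_pV(R_p\,\cdot)$ is the only solution of \eqref{problem} in the unit disc. Its height is $\Lambda_p$, so by \cite{AG}
\begin{equation}\label{Lambda}
\lim_{p\to+\infty}\Lambda_p=\sqrt e.
\end{equation}

\begin{theorem}[Optimal universal bound]\label{teo:universal}
Let $p>1$, let $\Omega\subsetneq\R^2$ be any domain, and let $u\in C^2(\Omega)$ be a positive solution of $-\Delta u=u^p$. Then
\[
u(x)\le\Lambda_p\,d(x)^{-2/(p-1)}\qquad\mbox{for all }x\in\Omega.
\]
Equality holds at $x$ if and only if $\Omega$ is a disc centred at $x$ and $u$ solves \eqref{problem}.
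\end{theorem}

With an unspecified constant this is the estimate of Dancer \cite{Da2} and of Pol\'a\v cik, Quittner and Souplet \cite{PQS}. Its analogues for the Liouville equation are the $\sup+\inf$ inequality of Shafrir \cite{Sh}, which rests on Suzuki's mean value inequality \cite{Su}, and the Schwarz lemma of Fournier, Kraus and Roth \cite{FKR}. Those results use Bol's inequality or the holomorphic representation of solutions, which are special to the exponential nonlinearity.

\medskip

Theorem \ref{teo:universal} allows us to describe concentration in rough domains. We only assume that $\Omega$ is bounded and that
\begin{equation}\label{holes}
\mbox{every component of $\R^2\setminus\Omega$ has diameter at least $\delta_0$, for some $\delta_0>0$.}
\end{equation}
This covers all bounded simply connected domains and all bounded Lipschitz domains. We do not treat the asymptotics in domains with arbitrarily small holes.

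\begin{theorem}[Heights of the peaks]\label{teo:heights}
Assume \eqref{holes}, and let $u_p$ be solutions to \eqref{problem} satisfying \eqref{energy}. Then, along a subsequence, there are $k\ge1$ and points $x_{1,p},\dots,x_{k,p}\in\Omega$ such that the limits
\begin{equation}\label{mi}
m_i=\sqrt e\,\lim_{p\to+\infty}d(x_{i,p})^{-2/p}\in[\sqrt e,+\infty)
\end{equation}
exist and the following holds for every small $\theta>0$. For large $p$ the discs $B_{i,p}=B_{\theta d(x_{i,p})}(x_{i,p})$ are disjoint and $pu_p\le C_\theta$ outside their union, and
\[
\sup_{B_{i,p}}u_p\to m_i,\qquad p\int_{B_{i,p}}u_p^p\to8\pi m_i,\qquad p\int_{B_{i,p}}u_p^{p+1}\to8\pi m_i^2 .
\]
In particular $\|u_p\|_\infty\to\max_im_i$ and $p\|\nabla u_p\|_2^2\to8\pi\sum_im_i^2$.
\end{theorem}

Thus \eqref{known} holds exactly when no peak approaches the boundary exponentially fast in $p$. This never happens in a Lipschitz domain, that is, a domain which is locally the region above a Lipschitz graph.

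\begin{theorem}[A priori bounds]\label{teo:apriori}
Let $\Omega$ be a bounded Lipschitz domain. There is $C=C(\Omega)$ such that every solution $u$ to \eqref{problem} with $p\ge2$ satisfies
\[
\|u\|_\infty\le\Lambda_p\,(Cp)^{4/(p-1)}.
\]
Hence $\limsup_{p\to+\infty}\|u_p\|_\infty\le\sqrt e$ for every family of solutions. If $\Omega$ is also simply connected, then $p\|\nabla u\|_2^2\le C$.
\end{theorem}

\begin{theorem}[Asymptotic behavior and quantization]\label{teo:lipschitz}
Let $\Omega$ be a bounded Lipschitz domain and let $u_p$ be solutions to \eqref{problem}. Assume that $\Omega$ is simply connected or that \eqref{energy} holds. Then $\|u_p\|_\infty\to\sqrt e$. Along a subsequence there is a set $\mathcal S=\{x_1,\dots,x_k\}$ of $k\ge1$ distinct points of $\Omega$ such that
\[
p\|\nabla u_p\|_2^2\to8\pi e\cdot k,\qquad pu_p\to8\pi\sqrt e\sum_{i=1}^kG(\cdot,x_i),
\]
the second limit holding in $C^0_{loc}(\bar\Omega\setminus\mathcal S)$ and in $C^2_{loc}(\Omega\setminus\mathcal S)$. Moreover
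\begin{equation}\label{location}
\nabla_xH(x_i,x_i)+\sum_{\ell\ne i}\nabla_xG(x_i,x_\ell)=0,\qquad i=1,\dots,k.
\end{equation}
\end{theorem}

The graph condition cannot be replaced by bi-Lipschitz equivalence to a smooth domain. In fact all the values allowed by \eqref{mi} occur in a single domain.

\begin{theorem}[Failure of quantization]\label{teo:example}
There is a bi-Lipschitz image $\Omega$ of the disc with the following property. For every $m\ge\sqrt e$ there are solutions $u_p$ to \eqref{problem}, defined for all large $p$, such that
\[
\|u_p\|_\infty\to m,\qquad p\|\nabla u_p\|_2^2\to8\pi m^2 .
\]
\end{theorem}

\section{Proof of Theorem \ref{teo:universal}}

We use the convex function
\[
\Phi(s)=\int_0^s\min\{\sigma^p,\sigma^{p-1}\}\,d\sigma ,
\]
which equals $s^{p+1}/(p+1)$ on $[0,1]$. The next lemma replaces Bol's inequality. It is a version of the Payne-Rayner inequality \cite{PR,Ban} for discs with arbitrary boundary values. Its proof combines a layer-cake decomposition with Talenti's theorem, as was done for the Euler equations by G\'omez-Serrano, Park, Shi and Yao \cite{GPSY}.

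\begin{lemma}\label{lem:bol}
If $u>0$ solves $-\Delta u=u^p$ in a neighbourhood of $\overline{B_r}$, then
\[
2\int_{B_r}\Phi(u)-r\int_{\partial B_r}\Phi(u)\le\frac1{4\pi}\Big(\int_{B_r}u^p\Big)^2 .
\]
\end{lemma}

\begin{proof}
Let $u^*$ be the decreasing rearrangement of $u|_{B_r}$, and put $P(\sigma)=\int_0^\sigma(u^*)^p$. By Sard's theorem, almost every $t>0$ is a regular value of $u$ and of $u|_{\partial B_r}$. For such $t$ the set $E_t=\{u>t\}\cap B_r$ has piecewise smooth boundary. Let $v$ solve $-\Delta v=u^p$ in $E_t$ with $v=0$ on $\partial E_t$, and extend it by zero. Talenti's theorem \cite{Ta} states that $v^*(s)\le\int_s^{|E_t|}\frac{P(\sigma)}{4\pi\sigma}\,d\sigma$. Therefore
\[
\int_{E_t}v\le\frac1{4\pi}\int_0^{|E_t|}P(\sigma)\,d\sigma .
\]
The function $h=(u-t)_+-v$ is continuous in $\overline{B_r}$, harmonic and nonnegative in $E_t$, and zero in $B_r\setminus E_t$. Hence it is subharmonic in $B_r$, and $2\int_{B_r}h\le r\int_{\partial B_r}h$. Since $v=0$ on $\partial B_r$, we get
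\[
2\int_{B_r}(u-t)_+-r\int_{\partial B_r}(u-t)_+\le\frac1{2\pi}\int_0^{|E_t|}P(\sigma)\,d\sigma .
\]
Multiply by $\Phi''(t)\ge0$ and integrate over $t>0$. The left side becomes that of the statement. As $\Phi'(s)\le s^p$, the right side becomes
\[
\frac1{2\pi}\int_0^{|B_r|}\Phi'(u^*)P\,d\sigma\le\frac1{2\pi}\int_0^{|B_r|}P'P\,d\sigma=\frac{P(|B_r|)^2}{4\pi}.\qedhere
\]
\end{proof}

We denote by $\bar f(r)$ the mean of a function $f$ on $\partial B_r$.

\begin{proposition}\label{prop:mean}
Let $u>0$ solve $-\Delta u=u^p$ in $B_R$, with $u(0)=1$. Then $R\le R_p$, and $\bar u/V$ is nonincreasing on $(0,R)$. If $R=R_p$, then $u=V$.
\end{proposition}

\begin{proof}
Put $r=e^\tau$ and $T=\log\min\{R,R_p\}$. Primes denote derivatives in $\tau$. For $\tau<T$ set
\[
b=\bar u(r),\qquad\mu=\frac1{2\pi}\int_{B_r}u^p,\qquad A=\frac1{2\pi}\int_{B_r}\Phi(u),
\]
and let $b_0,\mu_0,A_0$ be the same quantities for $V$. Then
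\[
b'=-\mu,\qquad\mu'=e^{2\tau}\,\overline{u^p},\qquad A'=e^{2\tau}\,\overline{\Phi(u)} .
\]
Lemma \ref{lem:bol} reads $A'\ge2A-\frac12\mu^2$. For $V$ equality holds: since $V\le1$, the function $A_0'-2A_0+\frac12\mu_0^2$ has zero derivative, and it vanishes at $-\infty$. Let
\[
D=A-A_0,\qquad n=\mu-\mu_0,\qquad z=b_0-b .
\]
These functions vanish at $-\infty$, $z'=n$, and
\begin{equation}\label{D}
D'\ge2D-\tfrac12(\mu+\mu_0)\,n=2D-\mu_0n-\tfrac12n^2 .
\end{equation}

We need two properties of $V$:
\begin{equation}\label{radial}
\mu_0'\le2\mu_0,\qquad\mu_0'(1-b_0)\le\mu_0^2 .
\end{equation}
The first holds because $V$ is decreasing. For the second, suppose that $\phi>0$, $\phi(-\infty)=0$ and $\phi'/\phi$ is nonincreasing. Then
\[
\phi(\tau)=\int_{-\infty}^\tau\frac{\phi'}{\phi}\,\phi\ \ge\ \frac{\phi'(\tau)}{\phi(\tau)}\int_{-\infty}^\tau\phi .
\]
This applies to $\phi=\mu_0'$, since $\mu_0''/\mu_0'=2-p\mu_0/b_0$, and shows that $\mu_0'/\mu_0$ is nonincreasing. So it applies to $\phi=\mu_0$ as well, and this gives the second inequality.

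\medskip
\emph{Step 1: $D\ge0$.} In this step only, replace $V$ by $aV(a^{(p-1)/2}\,\cdot)$ with $0<a<1$. Then \eqref{D} still holds, and $D>0$ near $-\infty$. The ratio $ps^{p-1}/\Phi'(s)=p/\min\{s,1\}$ is nonincreasing, so $s^p$ is a concave function of $\Phi(s)$. Thus
\[
s^p-b_0^p\le\frac p{b_0}\big(\Phi(s)-\Phi(b_0)\big)\qquad\mbox{for all }s>0 ,
\]
and taking means we get $n'\le(p/b_0)D'$. As long as $D$ stays positive, integration by parts gives
\[
n\le\frac p{b_0}D-\int_{-\infty}^\tau\Big(\frac p{b_0}\Big)'D\le\frac p{b_0}D .
\]
By \eqref{D}, $D'\ge-\frac{p(\mu+\mu_0)}{2b_0}D$, so $D$ never reaches zero. Now let $a\to1$.

\medskip
\emph{Step 2: $D'\ge-\mu_0n$ wherever $n<0$.} Let $(\tau_0,\tau_1)$ be a component of $\{n<0\}$. From $\mu'\ge0$ and \eqref{radial} we have $n'\ge-2\mu_0$, so $(n^2/4)'\le-\mu_0n$ on this interval. By \eqref{D},
\[
\big(D-\tfrac14n^2\big)'\ge2\big(D-\tfrac14n^2\big).
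\]
As $\tau\to\tau_0$ we have $e^{-2\tau}n^2\to0$: either $n(\tau_0)=0$, or $\tau_0=-\infty$ and $n=O(e^{2\tau})$. Together with Step 1 this gives $D\ge n^2/4$ on $(\tau_0,\tau_1)$. The claim now follows from \eqref{D}.

\medskip
\emph{Step 3: monotonicity.} Let
\[
W=b_0^2\,(z/b_0)'=nb_0+z\mu_0,\qquad\mbox{so that}\qquad W'=n'b_0+z\mu_0' .
\]
By the convexity of $s^p$ we have $n'\ge-p\mu_0'z/b_0$. Hence
\begin{equation}\label{W1}
W'\ge-(p-1)\mu_0'z\ge0\qquad\mbox{wherever }z\le0 .
\end{equation}
The function $g(s)=s^p-(p-1)\Phi(s)$ is also convex. Indeed its derivative is $ps^{p-1}-(p-1)s^p$ on $[0,1]$ and $s^{p-1}$ on $[1,\infty)$, which is increasing. Therefore
\[
n'-(p-1)D'=e^{2\tau}\big(\overline{g(u)}-g(b_0)\big)\ge-\frac{\mu_0'}{b_0}\big(p-(p-1)b_0\big)z ,
\]
which gives $W'\ge(p-1)\big[b_0D'-\mu_0'(1-b_0)z\big]$. By Step 2 and \eqref{radial},
\begin{equation}\label{W2}
W'\ge-(p-1)\mu_0W\qquad\mbox{wherever $z\ge0$ and $n<0$.}
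\end{equation}
At a point where $W<0$, either $z\le0$, or $z>0$ and $n<0$. In both cases $W'\ge0$. Since $W(-\infty)=0$, it follows that $W\ge0$ everywhere. So $b/b_0$ is nonincreasing, and in particular $z\ge0$. If $R>R_p$, this would give $\bar u(R_p)\le V(R_p)=0$. Hence $R\le R_p$.

\medskip
\emph{Step 4: the case $R=R_p$.} Let $\ell\in[0,1]$ be the limit of $b/b_0$ as $\tau\to T$, and suppose that $\ell<1$. The function $b$ is concave and tends to $0$ at $T$, so $\mu\to\ell\mu_0(T)$. Thus $n\to(\ell-1)\mu_0(T)<0$ and $W\to0$.

Let $(\tau_0,T)$ be the last component of $\{n<0\}$. By \eqref{W2}, the nonnegative function $e^{-(p-1)b_0}W$ is nondecreasing there, so $W=0$ on $(\tau_0,T)$. Then $z=(1-\ell)b_0$ and $n=-(1-\ell)\mu_0$ on this interval. This contradicts $n(\tau_0)=0$ if $\tau_0$ is finite, and $z(-\infty)=0$ if it is not.

So $\ell=1$ and $\bar u=V$. Then $\overline{u^p}=\bar u^{\,p}$, and by strict convexity $u$ is constant on each circle. Hence $u=V$.
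\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:universal}]
Let $a=u(x)$ and apply Proposition \ref{prop:mean} to $y\mapsto a^{-1}u(x+a^{-(p-1)/2}y)$, with $R=a^{(p-1)/2}d(x)$. The inequality $R\le R_p$ is the stated bound. If equality holds, then $u$ coincides in $B_{d(x)}(x)$ with the Dirichlet solution of this disc. Since $u>0$ in $\Omega$, the circle $\partial B_{d(x)}(x)$ does not meet $\Omega$, and so $\Omega$ is the disc. The converse follows from the definition of $\Lambda_p$.
\end{proof}

\section{Proof of Theorem \ref{teo:heights}}

We begin with two estimates for potentials.

\begin{lemma}\label{lem:green}
If $\Omega$ is bounded and satisfies \eqref{holes}, then
\begin{equation}\label{green}
G(x,y)\le\frac1{2\pi}\log^+\frac{d(x)}{|x-y|}+C,\qquad G(x,y)\le C\Big(\frac{d(x)}{|x-y|}\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Both bounds follow from $\sinh^2(\pi G(x,y))\le Cd(x)/|x-y|$. In any simply connected proper subdomain of $\C$ this holds with $C=1$. Indeed, let $\varphi$ be a Riemann map with $\varphi(0)=x$ and $\varphi(\zeta)=y$. Then $|\zeta|=e^{-2\pi G(x,y)}$, and Koebe's theorems give $|x-y|\le4d(x)|\zeta|/(1-|\zeta|)^2$.

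In general, let $z\in\partial\Omega$ be nearest to $x$, let $K$ be the component of $\hat\C\setminus\Omega$ containing $z$, and take $z'\in K$ with $|z-z'|=\delta_0/3$. The map $L(w)=1/(w-z')$ sends the component of $\hat\C\setminus K$ containing $\Omega$ onto a simply connected planar domain which omits $L(z)$. By conformal invariance and domain monotonicity,
\[
\sinh^2(\pi G(x,y))\le\frac{|L(x)-L(z)|}{|L(x)-L(y)|}=\frac{d(x)\,|y-z'|}{|x-y|\,|z-z'|}\le C\frac{d(x)}{|x-y|}.\qedhere
\]
\end{proof}

Next, if $0\le v\le M$, then
\begin{equation}\label{log}
\frac1{2\pi}\int_{B_s(x)}\log\frac s{|x-y|}\,v^p(y)\,dy\le\frac{\log^+(ps^2M^{p-1})}{4\pi}\int_{B_s(x)}v^p+\frac M{4p}.
\end{equation}
To see this, use $\log\frac s{|x-y|}\le\log^+\frac s\varepsilon+\log^+\frac\varepsilon{|x-y|}$ with $\varepsilon^{-2}=pM^{p-1}$.

The following lemma combines Theorem \ref{teo:universal} with the local Pohozaev identity, which is used in a similar way in \cite{DIP}. No classification of entire solutions is needed.

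\begin{lemma}\label{lem:local}
Let $v_p\in C^2(\overline{B_1})$ be positive solutions of $-\Delta v_p=v_p^p$, with $p\to+\infty$. Assume that $p\int_{B_1}v_p^p\le C$, that $pv_p$ is bounded on compact subsets of $\overline{B_1}\setminus\{0\}$, and that $\liminf\max v_p>0$. Then
\[
\max v_p\to\sqrt e,\qquad p\int_{B_1}v_p^p\to8\pi\sqrt e,\qquad p\int_{B_1}v_p^{p+1}\to8\pi e .
\]
\end{lemma}

\begin{proof}
The maximum points tend to $0$. By Theorem \ref{teo:universal} and \eqref{Lambda}, we may assume that the three quantities have finite limits $M$, $\beta$, $E$, with $0<M\le\sqrt e$. Clearly $E\le M\beta$.

We have $pv_p^p\rightharpoonup\beta\delta_0$. So, along a subsequence, $pv_p$ converges in $C^1_{loc}(B_1\setminus\{0\})$ to $-\frac\beta{2\pi}\log|x|$ plus a function harmonic in $B_1$. Multiply the Pohozaev identity
\[
\frac2{p+1}\int_{B_r}v_p^{p+1}=r\int_{\partial B_r}\Big((\partial_\nu v_p)^2-\frac12|\nabla v_p|^2+\frac{v_p^{p+1}}{p+1}\Big)
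\]
by $p^2$, and let $p\to+\infty$ and then $r\to0$. This gives $\beta^2=8\pi E$, whence $\beta\le8\pi M$.

The Green function of $B_1$ is at most $\frac1{2\pi}\log\frac2{|x-y|}$, and $v_p=O(1/p)$ on $\partial B_1$. The representation formula at a maximum point and \eqref{log} therefore yield the first inequality in
\[
M\le\frac\beta{4\pi}\log^+M\le2M\log^+M\le M .
\]
All these must be equalities. So $M=\sqrt e$, $\beta=8\pi\sqrt e$ and $E=8\pi e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:heights}]
Since $\int u_p^{p+1}=\|\nabla u_p\|_2^2$, H\"older's inequality and \eqref{energy} give $p\int_\Omega u_p^p\le C$. Let $M_p=\|u_p\|_\infty$. Then $M_p^{p-1}\ge\lambda_1(\Omega)$, so $\liminf M_p\ge1$. The formula $u_p(x)=\int_\Omega G(x,y)u_p^p(y)\,dy$, together with \eqref{green} and \eqref{log}, gives $M_p\le C(1+\log^+M_p)$. Hence $M_p\le C$. Applying \eqref{log} again, with $s=\theta d(x)$ and $0<\theta<1$, we obtain
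\begin{equation}\label{mass}
u_p(x)\le\frac{C_\theta}p+C\,p\int_{B_{\theta d(x)}(x)}u_p^p ,
\end{equation}
where $C$ does not depend on $\theta$.

Call $(x_p)$ a \emph{peak} if $u_p(x_p)\ge\frac12$. Call two peaks \emph{distinct} if $\liminf|x_p-x_p'|/d(x_p)>0$; this relation is symmetric because $d$ is $1$-Lipschitz. By \eqref{mass} there is $\eta>0$ such that, for every peak and every $\theta$,
\begin{equation}\label{eta}
p\int_{B_{\theta d(x_p)}(x_p)}u_p^p\ge\eta\qquad\mbox{for $p$ large.}
\end{equation}
For finitely many distinct peaks these discs are disjoint when $\theta$ is small. So the number of distinct peaks is at most $C/\eta$. Passing to a subsequence, we choose distinct peaks $x_{1,p},\dots,x_{k,p}$, with $k\ge1$, to which no peak can be added along any further subsequence. Put $d_{i,p}=d(x_{i,p})$.

By maximality, for each small $\theta$ and all large $p$ we have $u_p<\frac12$ outside $\bigcup_iB_{\theta d_{i,p}/2}(x_{i,p})$. If $y$ belongs to this union and $x\notin\bigcup_iB_{i,p}$, then $G(x,y)=G(y,x)\le C_\theta$ by \eqref{green}. Consequently
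\[
u_p(x)\le C2^{-p}+C_\theta\int_\Omega u_p^p\le\frac{C_\theta}p\qquad\mbox{for }x\notin\textstyle\bigcup_iB_{i,p}.
\]

By \eqref{eta} and $M_p\le C$ we have $d_{i,p}^2\ge C^{-p}$. As $\Omega$ is bounded, we may assume that $d_{i,p}^{2/p}\to\lambda_i\in(0,1]$. Set $r=\theta d_{i,p}$ and
\[
v_p(y)=r^{2/(p-1)}u_p(x_{i,p}+ry).
\]
Then $r^{2/(p-1)}\to\lambda_i$, and
\[
\int_{B_1}v_p^p=r^{\frac2{p-1}}\int_{B_{i,p}}u_p^p,\qquad\int_{B_1}v_p^{p+1}=r^{\frac4{p-1}}\int_{B_{i,p}}u_p^{p+1}.
\]
The bound $pu_p\le C_\theta$, used for all smaller values of $\theta$, shows that Lemma \ref{lem:local} applies to $v_p$. It gives the three limits with $m_i=\sqrt e/\lambda_i$. The last assertions follow because $u_p=O(1/p)$ outside the discs.
\end{proof}

\section{Proof of Theorems \ref{teo:apriori} and \ref{teo:lipschitz}}

Let $\Omega$ be a bounded Lipschitz domain and let $u$ solve \eqref{problem}. Then $u\in C^0(\bar\Omega)$. We use the following standard facts; see \cite{JK,Ke}. They apply because $u$ is the sum of a $C^1(\R^2)$ Newtonian potential and a harmonic function with Lipschitz boundary values.

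First, $\nabla u$ has nontangential boundary values in $L^2(\partial\Omega)$, and for every smooth vector field $Y$ the Rellich identity holds:
\begin{equation}\label{rellich}
\int_{\partial\Omega}(\partial_\nu u)^2\,Y\cdot\nu=\int_\Omega\Big(2\,DY\nabla u\cdot\nabla u-|\nabla u|^2\dive Y+\frac{2u^{p+1}}{p+1}\dive Y\Big).
\end{equation}
Second, $|\partial_\nu u|\,d\sigma=\int_\Omega\omega^y\,u^p(y)\,dy$, where $\omega^y$ is the harmonic measure. Moreover $\omega^y(B_{2s}(z))\ge c>0$ whenever $z\in\partial\Omega$ and $y\in\Omega\cap B_s(z)$. By the Cauchy-Schwarz inequality it follows that
\begin{equation}\label{flux}
\int_{\Omega\cap B_s(z)}u^p\le C\sqrt s\,\|\partial_\nu u\|_{L^2(\partial\Omega\cap B_{2s}(z))}\qquad\mbox{for }z\in\partial\Omega,\ s>0 .
\end{equation}
Finally, gluing the directions of the local graphs with a partition of unity gives a smooth outward field $Y_0$ with $Y_0\cdot\nu\ge c>0$ almost everywhere on $\partial\Omega$.

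\begin{proof}[Proof of Theorem \ref{teo:apriori}]
Let $M=\|u\|_\infty$, $I=\int_\Omega u^p$ and $N=\|\partial_\nu u\|_{L^2(\partial\Omega)}$. Then $I\le CN$. By \eqref{rellich} with $Y=Y_0$,
\[
N^2\le C\int_\Omega u^{p+1}\le CMI\le CMN .
\]
So $I\le CN\le CM$, and \eqref{flux} gives $\int_{\Omega\cap B_s(z)}u^p\le CM\sqrt s$.

Let $x_0$ be a maximum point and $d=d(x_0)$. We claim that $d\ge cp^{-2}$, and we may assume that $d\le1$. Split $M=\int_\Omega G(x_0,y)u^p\,dy$ at $|y-x_0|=\sqrt d$. Outside this circle use the second bound in \eqref{green}. Inside it use the first bound and \eqref{log}. We obtain
\[
M\le CMd^{1/4}+CM\sqrt d\,\log^+(pd^2M^{p-1})+\frac M{4p}.
\]
By Theorem \ref{teo:universal}, $d^2M^{p-1}\le\Lambda_p^{p-1}\le C^p$. Hence $\frac34\le Cd^{1/4}+Cp\sqrt d$, which proves the claim. Theorem \ref{teo:universal} at $x_0$ now gives $M\le\Lambda_p(Cp)^{4/(p-1)}$.

Suppose next that $\Omega$ is simply connected, so that $\partial\Omega$ is a Jordan curve. We identify $\R^2$ with $\C$ and fix $z_0\in\Omega$. The outward field $Y_0$ has winding number one along $\partial\Omega$. Hence $Y_0(z)/(z-z_0)$ has a continuous argument $\vartheta$ on $\partial\Omega$. By Walsh's theorem \cite{Wa}, every continuous function on a Jordan curve is a uniform limit of harmonic polynomials. Choose a complex polynomial $g$ with $\operatorname{Im}g$ so close to $\vartheta$ that the entire function
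\[
Y(z)=(z-z_0)e^{g(z)}
\]
satisfies $Y\cdot\nu\ge c>0$ almost everywhere on $\partial\Omega$. For a holomorphic field the first two terms on the right of \eqref{rellich} cancel. Thus $I^2\le CN^2\le CMI/p$, and so $p\|\nabla u\|_2^2\le pMI\le CM^2\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:lipschitz}]
By Theorem \ref{teo:apriori}, \eqref{energy} holds in both cases. Apply Theorem \ref{teo:heights} with a small $\theta\le\frac12$, and assume that $x_{i,p}\to x_i\in\bar\Omega$.

Suppose that some $x_i=z$ lies on $\partial\Omega$. Choose $s_0>0$ so small that $|x_j-z|>10s_0$ whenever $x_j\ne z$, and that $\xi\cdot\nu\ge c>0$ on $\partial\Omega\cap B_{4s_0}(z)$ for some constant vector $\xi$. For large $p$ no disc $B_{j,p}$ meets $B_{4s_0}(z)\setminus B_{s_0}(z)$, so $u_p\le C/p$ there. Caccioppoli's inequality gives
\[
\int_{\Omega\cap(B_{3s_0}(z)\setminus B_{2s_0}(z))}\big(|\nabla u_p|^2+u_p^{p+1}\big)\le\frac C{p^2}.
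\]
Use \eqref{rellich} with $Y=\chi\xi$, where $\chi\ge0$ is supported in $B_{3s_0}(z)$ and equals $1$ on $B_{2s_0}(z)$. We find $\|\partial_\nu u_p\|_{L^2(\partial\Omega\cap B_{2s_0}(z))}\le C/p$. By \eqref{flux},
\[
p\int_{\Omega\cap B_s(z)}u_p^p\le C\sqrt s\qquad\mbox{for all }s\le s_0 .
\]
This is impossible for small $s$, because $B_{i,p}$ shrinks to $z$ and $p\int_{B_{i,p}}u_p^p\to8\pi m_i$.

Therefore all the $x_i$ lie in $\Omega$. They are distinct, since the discs $B_{i,p}$ are disjoint, and $m_i=\sqrt e$ by \eqref{mi}. This gives the limit of the energy. It also gives $\|u_p\|_\infty\to\sqrt e$ for the whole family, since the argument applies to any subsequence.

Moreover $pu_p^p\rightharpoonup8\pi\sqrt e\sum_i\delta_{x_i}$, and $u_p=O(1/p)$ away from $\mathcal S$. The convergence of $pu_p$ then follows from the representation formula and interior estimates. Finally, multiply the identity
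\[
\int_{\partial B_r(x_i)}\Big(\partial_\nu u_p\nabla u_p-\frac12|\nabla u_p|^2\nu+\frac{u_p^{p+1}}{p+1}\nu\Big)=0
\]
by $p^2$, and let $p\to+\infty$ and then $r\to0$. The limit is a nonzero multiple of the left side of \eqref{location}.
\end{proof}

\section{Proof of Theorem \ref{teo:example}}

The domain is a self-similar string of beads. We find a local extremal of the Sobolev inequality in an exponentially small bead. The idea of trapping solutions with thin necks goes back to the dumbbell domains of Dancer \cite{Da1}.

Let $\delta=10^{-3}$. Let $\psi:\R\to[\delta,1]$ be smooth and $1$-periodic, with $\psi(0)=\delta$ and $\psi=1$ on $[\frac14,\frac34]$. Set
\[
\Omega=\{(s,t):\ 0<s<1,\ |t|<s\,\psi(\log_2s)\}.
\]
The maps $(s,t)\mapsto(s,t\,\psi(\log_2s)^{\pm1})$ have bounded derivatives on the triangle $\{0<s<1,\ |t|<s\}$, which contains $\Omega$. So $\Omega$ is a bi-Lipschitz image of this triangle, and hence of the disc.

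Let $z_j=(2^{-j},\delta2^{-j})\in\partial\Omega$. For $j\ge2$ and $r=2^{-j}$, divide $\Omega$ into a bead $\omega_1$, two necks $\omega_2$, and the remainder $\omega_3$:
\begin{gather*}
\omega_2=\Omega\cap\big(B_{3\delta r}(z_j)\cup B_{6\delta r}(z_{j-1})\big),\\
\omega_1=\big(\Omega\cap\{r<s<2r\}\big)\setminus\omega_2,\qquad\omega_3=\Omega\setminus(\omega_1\cup\omega_2).
\end{gather*}
The bead contains a disc of radius $r/5$ and is contained in $B_{4r}(z_j)$. By self-similarity, $\operatorname{dist}(\omega_1,\omega_3)\ge cr$ with $c$ independent of $j$. So \eqref{green} gives
\begin{equation}\label{cross}
G\le C\quad\mbox{on }\omega_1\times\omega_3,\qquad\mbox{uniformly in }j.
\end{equation}

Put $q=(p+1)/p$ and $Q(\rho)=\iint G(x,y)\rho(x)\rho(y)\,dx\,dy$. By duality,
\begin{align*}
Q_i&:=\sup\{Q(\rho):\ \rho\ge0,\ \rho=0\mbox{ outside }\omega_i,\ \|\rho\|_q\le1\}\\
&\phantom{:}=\sup\{\|v\|^2_{L^{p+1}(\omega_i)}:\ v\in H^1_0(\Omega),\ \|\nabla v\|_2\le1\}.
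\end{align*}
Let $\kappa_p$ be the best constant in $\|v\|_{p+1}^2\le\kappa_p\|\nabla v\|_2^2$ on $H^1_0(B_1)$. By \cite{RW1}, $\kappa_p/p\to1/(8\pi e)$.

\begin{lemma}\label{lem:Q}
With $\gamma=2/(p+1)$ we have
\[
(r^2/25)^\gamma\kappa_p\le Q_1\le(256r^2)^\gamma\kappa_p,\qquad Q_2\le8^{-\gamma}Q_1,\qquad Q_3\le4^\gamma\kappa_p .
\]
\end{lemma}

\begin{proof}
The lower bound for $Q_1$ follows by scaling, and the bound for $Q_3$ follows from $\Omega\subset B_2$.

For $\ell>0$, the function $\varphi(\zeta)=z_j-i\ell\big(\frac{1+\zeta}{1-\zeta}\big)^2$ maps the unit disc onto the complement of the vertical half-line above $z_j$. This complement contains $\Omega$. Where $|\varphi-z_j|\le\ell$ we have $|1+\zeta|\le|1-\zeta|$, hence $|1-\zeta|\ge1$ and $|\varphi'|\le4\ell$. By the conformal invariance of the Dirichlet integral,
\[
\int_{\Omega\cap B_\ell(z_j)}|v|^{p+1}\le16\ell^2\kappa_p^{(p+1)/2}\qquad\mbox{if }v\in H^1_0(\Omega),\ \|\nabla v\|_2\le1 ,
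\]
and the same holds at $z_{j-1}$. This gives the upper bound for $Q_1$. It also gives $Q_2\le(720\delta^2r^2)^\gamma\kappa_p$, and $25\cdot720\,\delta^2<1/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:example}]
Choose $j=j(p)\to\infty$ so that $r^{-2/p}\to m/\sqrt e$. By Lemma \ref{lem:Q}, $Q_1/p\to1/(8\pi m^2)$, and $Q_3\le KQ_1$ for some constant $K\ge1$. Let $\eta=(8K)^{-2}$ and $a_i(\rho)=\int_{\omega_i}\rho^q$, and define
\[
\mathcal K=\{\rho\ge0:\ \|\rho\|_q\le1,\ a_2\le\tfrac12,\ a_3\le\eta\}.
\]
This set is weakly compact in $L^q(\Omega)$ and $Q$ is weakly continuous. So $Q$ has a maximizer $\rho$ in $\mathcal K$, and $Q(\rho)\ge Q_1$.

We show that $a_2<\frac12$ and $a_3<\eta$ for large $p$. Write $\rho_i=\rho\,\mathbf 1_{\omega_i}$, and put
\[
\alpha_1=(1-a_2-a_3)^{1/q}\ge\tfrac14,\qquad\alpha_3=a_3^{1/q}\le\sqrt\eta .
\]
Then $K\alpha_3\le\alpha_1/2$. By \eqref{cross} and H\"older's inequality, for large $p$,
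\[
Q(\rho_1+\rho_3)\le Q_1\alpha_1^2+KQ_1\alpha_3^2+C\alpha_1\alpha_3\le Q_1\big(\alpha_1+\tfrac12\alpha_3\big)^2 .
\]
Since $\sqrt Q$ satisfies the triangle inequality,
\begin{equation}\label{split}
1\le\sqrt{Q(\rho)/Q_1}\le(1-a_2-a_3)^{1/q}+8^{-\frac1{p+1}}a_2^{1/q}+\tfrac12a_3^{1/q}.
\end{equation}
The right side equals $1-\frac12a_3+o(1)$. Hence $a_3\to0$ and $Q(\rho)/Q_1\to1$. If $a_2=\frac12$, then H\"older's inequality, applied to the first and third terms, bounds the right side of \eqref{split} by
\[
\tfrac12\Big[(2+2^{-p})^{\frac1{p+1}}+4^{-\frac1{p+1}}\Big]=1-\frac{\log2}{2(p+1)}+o\Big(\frac1p\Big)<1 .
\]
This is a contradiction.

Thus $\rho$ is a local maximizer of $Q$ on the convex set $\{\rho\ge0,\ \|\rho\|_q\le1\}$. Let $v=\int_\Omega G(\cdot,y)\rho(y)\,dy>0$. Taking the first variation, we see that $\rho$ maximizes $\rho'\mapsto\int v\rho'$ on this set. By the equality case of H\"older's inequality, $\rho=(v/Q(\rho))^p$. Therefore $u_p=Q(\rho)^{-p/(p-1)}v$ solves \eqref{problem}, and
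\[
p\|\nabla u_p\|_2^2=p\,Q(\rho)^{-\frac{p+1}{p-1}}\to8\pi m^2 .
\]

It remains to identify the height. Apply Theorem \ref{teo:heights} to any subsequence. Since $u_p^{p+1}$ is proportional to $\rho^q$ and $a_3\to0$, along a further subsequence some disc $B_{i,p}$ meets $\omega_1\cup\omega_2$. Then $d(x_{i,p})\le Cr$, so $m_i\ge m$ by \eqref{mi}. But $\sum_im_i^2=m^2$. Hence $k=1$ and $m_1=m$, that is, $\|u_p\|_\infty\to m$.
\end{proof}

\end{document}
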